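\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Random Ergodic Averages in $L^1$ up to Cubic Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Select each positive integer $n$ independently with probability $n^{-\alpha}$. The resulting sequence almost surely satisfies the pointwise ergodic theorem in $L^1$ when $\alpha<1/2$, by a theorem of LaVictoire, and when $\alpha=1/2$, by a theorem of Burstein, Catani and Krause. We prove this for all $0<\alpha\le 2/3$, which includes random sequences of cubic growth. We also show that the $L^1$ theorem fails for random sequences that are not polynomially bounded, and we find the exact Orlicz class that replaces $L^1$ for a wide range of such sequences. The positive result is proved by enclosing an arbitrary test set in successively smaller sets that have short descriptions.
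\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a measure-preserving transformation of a $\sigma$-finite measure space $(X,\mu)$. An increasing sequence of integers $\{a_n\}$ is \emph{universally $L^p$-good} if, in every such system and for every $f\in L^p(X,\mu)$, the averages
\begin{equation}\label{eq:avg}
\frac1N\sum_{n\le N}f(T^{a_n}x)
\end{equation}
converge almost everywhere. Bourgain \cite{B1,B2} proved that polynomial sequences are universally $L^p$-good for $p>1$. For $p=1$ this fails along the squares \cite{BM}, and along the cubes and all higher powers \cite{LV2}. It holds along $\lfloor n^c\rfloor$ for $c$ near $1$ \cite{UZ}, currently for $1<c<7/6$ \cite{KS}, and Christ \cite{Ch} constructed universally $L^1$-good sequences of every polynomial growth.

This paper concerns the random model of \cite{B1}. Throughout, $\sigma_n\in(0,1]$ is nonincreasing,
\[
\Sigma(N):=\sum_{n\le N}\sigma_n\to\infty,
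\]
the $X_n$ are independent Bernoulli variables with means $\sigma_n$, and $a_1<a_2<\cdots$ are the integers with $X_n=1$. If $\sigma_n=n^{-\alpha}$ with $0<\alpha<1$, then almost surely $a_n\approx n^{1/(1-\alpha)}$, and Bourgain showed that the sequence is universally $L^p$-good for all $p>1$. LaVictoire \cite{LV1} obtained $p=1$ for $\alpha<1/2$. Burstein, Catani and Krause \cite{BCK} reached $\alpha=1/2$, and suggested that their method might extend to $\alpha<2/3$. Our main result covers that range together with its endpoint, where $a_n\approx n^3$.

\begin{theorem}\label{thm:main}
Let $\sigma_n=n^{-\alpha}$ with $0<\alpha\le2/3$, or more generally suppose that
\begin{equation}\label{eq:hyp}
\sigma_n\gtrsim n^{-2/3},\qquad \liminf_{n\to\infty}\sigma_{2n}/\sigma_n>1/2 .
\end{equation}
Then almost surely $\{a_n\}$ is universally $L^1$-good, and the maximal function of the averages \eqref{eq:avg} is of weak type $(1,1)$.
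\end{theorem}

Bourgain's theory for $p>1$ allows much sparser sequences, such as $\sigma_n=(\log n)/n$. The $L^1$ theorem does not extend that far. Call an invertible ergodic transformation of a nonatomic probability space an \emph{ergodic system}.

\begin{theorem}\label{thm:bad}
Suppose that $\liminf_{N\to\infty}\log\Sigma(N)/\log N=0$. Then almost surely every ergodic system carries a nonnegative $f\in L^1$ for which the averages \eqref{eq:avg} are unbounded almost everywhere.
\end{theorem}

To describe what replaces $L^1$, put
\[
N(x):=\min\{N\ge1:\Sigma(N)\ge x\},\qquad N_j:=N(2^j),\qquad \ell_j:=\log N_j,
\]
and let $\Phi(x):=x\log\log(16+N(x))$.

\begin{theorem}\label{thm:orlicz}
Suppose that $\limsup_j\ell_{j+1}/\ell_j<2$. Then the following hold almost surely.
\begin{enumerate}
\item[(a)] In every system, the averages \eqref{eq:avg} converge almost everywhere whenever $\int\Phi(|f|)\,d\mu<\infty$.
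\item[(b)] Suppose also that $\ell_j\gtrsim j^{1+\epsilon}$ for some $\epsilon>0$. Let $\Psi$ be nondecreasing, with $\Psi(0)=0$ and $\Psi=o(\Phi)$ at infinity. Then every ergodic system carries an $f\ge0$ with $\int\Psi(f)\,d\mu<\infty$ whose averages are unbounded almost everywhere.
\end{enumerate}
\end{theorem}

Thus the exact class is $L\log\log L$ when $\sigma_n\approx n^{-1}\exp((\log n)^c)$ with $0<c<1$, and it is $L\log L$ when $\sigma_n\approx n^{-1}(\log n)^c$ with $c>0$.

It is natural to expect Theorem \ref{thm:main} for every $\alpha<1$. We do not prove this. For $2/3<\alpha<1$ we obtain only convergence in $L\log\log L$, from Theorem \ref{thm:orlicz}(a).

Sections \ref{sec:setup} and \ref{sec:restricted} reduce Theorem \ref{thm:main} to an estimate for indicators of sparse sets, following \cite{Ch,BCK}. They also prove Theorem \ref{thm:orlicz}(a), by a count of scales familiar from lacunary maximal functions (compare \cite{STW}). Sections \ref{sec:bilinear}--\ref{sec:proof} prove the estimate for sparse sets, and Section \ref{sec:div} proves the divergence results.

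From \cite{BCK} we also take the removal of collisions with heavy centers, and the use of a random sample of the test set, in the manner of Maurey, to make a union bound possible. The new step is an iteration, outlined in Section \ref{sec:overview}. The idea of enclosing sets in a few ``containers'' goes back to Kleitman and Winston \cite{KW}, and Alon and Pham \cite{AP} have applied low-complexity approximations to random Cayley graphs.

\subsection{Notation}
We write $a\lesssim b$ or $a=O(b)$ when $|a|$ is at most a constant multiple of $b$, and $a\approx b$ when $a\lesssim b\lesssim a$. Constants may depend on $\{\sigma_n\}$, and a subscript $\omega$ allows dependence on the random outcome. The centered Hardy--Littlewood maximal operator on $\Z$ is $M_{\rm HL}$.

On a finite abelian group $G$ we use counting measure. Let $\tau_vf(x)=f(x-v)$, let $P_H$ be multiplication by $\one_H$, and let $\Pi$ be the orthogonal projection onto the constants. For a set or list $S$ in $G$, put
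\[
T_S:=\sum_{v\in S}\tau_v,\qquad Z_S:=T_S-|S|\Pi .
\]
For a matrix $K$ we write $\|K\|$ for the operator norm, $\|K\|_F$ for the Frobenius norm, and $\|K\|_{S_4}=\|K^*K\|_F^{1/2}$ for the Schatten $4$-norm. If $|K|\le K'$ entrywise, then each of these norms of $K$ is at most that of $K'$.

\section{Setup and Reduction to a Maximal Inequality}\label{sec:setup}

By the strong law of large numbers, $\sum_{n\le N}X_n\sim\Sigma(N)$ almost surely. We may therefore replace \eqref{eq:avg} by
\[
A_Nf:=\frac1{\Sigma(N)}\sum_{n\le N}X_n\,f\circ T^n .
\]
Under \eqref{eq:hyp}, the numbers $2^k\sigma_{2^k}$ eventually grow geometrically. Hence $\Sigma(N)\approx N\sigma_N\approx\Sigma(2N)-\Sigma(N)$, and so
\begin{equation}\label{eq:scales}
N_j\approx N_{j-1},\qquad N_j\,\sigma_{N_{j-1}}\approx2^j,\qquad N_j\lesssim 2^{3j}.
\end{equation}
In particular \eqref{eq:hyp} implies the hypothesis of Theorem \ref{thm:orlicz}, which we now assume. It gives a $\delta>0$ with
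\begin{equation}\label{eq:delta}
\ell_{m+s}\lesssim2^{(1-\delta)s}\ell_m\quad(m\ge1,\ s\ge0),\qquad \log N\lesssim\Sigma(N)^{1-\delta}.
\end{equation}
Bernstein's inequality at $N^2$ equally spaced frequencies and the Borel--Cantelli lemma then give the standard bound
\begin{equation}\label{eq:fourier}
\sup_{\beta}\Big|\sum_{n\le N}(X_n-\sigma_n)e^{2\pi in\beta}\Big|\lesssim_\omega\sqrt{\Sigma(N)\log N},\qquad N\ge2.
\end{equation}

Let $I_1=[1,N_1]$ and $I_j=(N_{j-1},N_j]$ for $j\ge2$, and put
\[
\mu_j:=2^{-j}\sum_{n\in I_j}X_n\delta_n,\qquad \nu_j:=\mu_j-\E\mu_j .
\]

\begin{theorem}\label{thm:max}
Almost surely there is $C_\omega<\infty$ such that, for all finitely supported $f\ge0$ on $\Z$,
\[
\Big|\Big\{\sup_j\mu_j*f>C_\omega\Big\}\Big|\le C_\omega\sum_x\Phi(f(x)).
\]
Under \eqref{eq:hyp}, the same holds with $\Phi(x)$ replaced by $x$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:orlicz}(a) assuming Theorem \ref{thm:max}]
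First let $0\le f\in L^1\cap L^2$. The averages $\Sigma(N)^{-1}\sum_{n\le N}\sigma_nf\circ T^n$ converge almost everywhere, by Birkhoff's theorem and summation by parts. By \eqref{eq:delta}, \eqref{eq:fourier} and von Neumann's inequality, they differ from $A_Nf$ by $O_\omega(\Sigma(N)^{-\delta/2}\|f\|_2)$ in $L^2$. So $A_Nf$ has the same limit along $N=N(\rho^i)$, for each $\rho>1$. Letting $\rho\downarrow1$ and using positivity gives convergence of the whole sequence.

For $N\in I_j$, the kernel of $A_N$ is $\lesssim\sum_{i\le j}2^{i-j}\mu_i$. By Calder\'on's transference principle \cite{Ca}, the inequalities of Theorem \ref{thm:max} therefore hold for $\sup_NA_Nf$ in every system. For general $f$, apply them to $\lambda|f|\one_{\{|f|>h\}}$, and let $h\to\infty$ and then $\lambda\to\infty$. Since $\Phi(2x)\lesssim\Phi(x)$ and $f\one_{\{|f|\le h\}}\in L^1\cap L^2$, the sequence $A_Nf$ is Cauchy almost everywhere.
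\end{proof}

\section{The Restricted Estimate}\label{sec:restricted}

The following estimate for sparse sets is the heart of the paper.

\begin{proposition}\label{prop:key}
Assume \eqref{eq:hyp}. Almost surely, the following holds whenever $1\le s<j$ and $A$ is a subset of an interval of length $N_j$ with $|A|\le2^{s-j}N_j$. There are functions $g,b\ge0$ such that
\[
\mu_j*\one_A\le O(|A|/N_j)+g+b,\qquad \|g\|_2^2\lesssim_\omega2^{0.9s-j}|A|,\qquad\|b\|_1\lesssim_\omega2^{-0.1s}|A|.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:max}, given Proposition \ref{prop:key}}
For $m\ge1$ let $E_m=\{2^m\le f<2^{m+1}\}$ and $f^m=2^m\one_{E_m}$. Since $|\operatorname{supp}\mu_j|\lesssim_\omega2^j$, the union of the sets $E_m+\operatorname{supp}\mu_j$ over $j\le m$ has size $\lesssim_\omega\|f\|_1$. So does $\{M_{\rm HL}f\ge1/5\}$. Outside these two sets,
\[
\mu_j*f\le O_\omega(1)+2\sum_{1\le s<j}\mu_j*f^{j-s}.
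\]
We will bound the last sum there by $O(1)+\sum_s(g_{j,s}+b_{j,s})$, where for some $c>0$
\begin{equation}\label{eq:gb}
\|g_{j,s}\|_2^2\lesssim_\omega2^{-cs}\|f^{j-s}\|_1,\qquad\sum_{j,s}\|b_{j,s}\|_1\lesssim_\omega\sum_x\Phi(f(x)).
\end{equation}
Then $\sum_s(\sum_jg_{j,s}^2)^{1/2}$ has squared $\ell^2$ norm $\lesssim_\omega\|f\|_1$, and Chebyshev's inequality finishes the proof.

In the general case, $(\E\mu_j)*f\lesssim M_{\rm HL}f$ because $\sigma_n$ is nonincreasing, so it is enough to treat $|\nu_j*f^m|$ with $m=j-s$. If $2^{\delta s/2}\ge\ell_m$, take this function as $g_{j,s}$. By \eqref{eq:delta} and \eqref{eq:fourier}, its squared norm is
\[
\lesssim_\omega\ell_j2^{-s}\|f^m\|_1\lesssim2^{-\delta s/2}\|f^m\|_1 .
\]
Otherwise take it as $b_{j,s}$. This happens for $O(\log(2+\ell_m))$ values of $s$, each contributing $O_\omega(\|f^m\|_1)$. This gives \eqref{eq:gb}.

Now assume \eqref{eq:hyp}, and partition $\Z$ into intervals $I$ of length $N_j$. If $\sum_If>N_j$, then $I+I_j\subseteq\{M_{\rm HL}f\ge1/5\}$, so $I$ may be ignored. For the other intervals, apply Proposition \ref{prop:key} to $A=E_{j-s}\cap I$, multiply by $2^{j-s}$, and restrict to $I+I_j$. These windows have bounded overlap. The constant terms sum over $s$ to $O(N_j^{-1}\sum_If)=O(1)$. The other terms give \eqref{eq:gb} with $c=0.1$ and with $\|f\|_1$ in place of $\sum\Phi(f)$. \qed

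\section{Reduction to a Bilinear Estimate}\label{sec:bilinear}

Until the end of Section \ref{sec:proof}, $W$ is a large integer, $L:=\log W$, and $G$ is an abelian group whose order
\[
N\approx W^3
\]
has no prime factor below $1000$. We write $a\lessapprox b$ for $a\lesssim L^{O(1)}b$.

\begin{proposition}\label{prop:bil}
Let $U$ and $V$ each consist of $W$ uniform random elements of $G$, all independent. With probability $1-O(1/W)$, the following holds for all integers $1\le t\le L^4$ and all $A\subseteq G$ with $|A|\le tN/W$. Writing $n=T_U\one_A$ and $n'=T_V\one_A$,
\begin{equation}\label{eq:bil}
\sum_{y:\ n(y),\,n'(y)\le t}n(y)n'(y)\le\frac{W^2|A|^2}{N}+O(t^{4/5}W|A|).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:key}, given Proposition \ref{prop:bil}}
Let $S$ be a list of $2W$ independent uniform elements of $G$. For $A\subseteq G$ put $d=T_S\one_A$, $M=2W|A|$ and $\bar d=M/N$. We claim that with probability $1-O(W^{-1/2})$,
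\begin{equation}\label{eq:capped}
\sum_{d\le t}d^2\le M\big(\bar d+O(t^{4/5})\big)\qquad\text{for all $A$ and all $t\ge\max(1,\bar d)$.}
\end{equation}
For $t>L^4-1$ this follows from $\|Z_S\|\le L\sqrt W$, which holds by Hoeffding's inequality. For smaller $t$, which we may take to be an integer, split $S$ at random into halves $U,V$. The mean of $n(y)n'(y)$ is then at least $d(y)(d(y)-1)/4$. By Markov's inequality, with the stated probability the conclusion of Proposition \ref{prop:bil} holds for all but a fraction $W^{-1/2}$ of the splittings. For the others, the left side of \eqref{eq:bil} is at most $tW|A|$. Averaging over splittings gives \eqref{eq:capped}.

Let $\kappa\ge\max(1,\bar d)$ and $t=\kappa^{1.1}$, and set $b=d\one_{\{d>t\}}$ and $g=|d-\bar d|\one_{\{d\le t\}}$. Then $d\le\bar d+g+b$. Applying \eqref{eq:capped} at the levels $2^{i+1}t$ and $t$ gives
\begin{align*}
\|b\|_1&\lesssim M\sum_{i\ge0}\frac{\kappa+(2^it)^{4/5}}{2^it}\lesssim\kappa^{-0.1}M,\\
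\|g\|_2^2&\le\sum_{d\le t}d^2-2\bar d\,(M-\|b\|_1)+\bar dM\lesssim\kappa^{0.9}M.
\end{align*}

We now pass to the integers. If $\sigma_n>1/2$ for all $n$, then $N_j\lesssim2^j$ and we may take $g=b=0$. Otherwise let $j$ be large, choose a prime $p\in(4N_j,8N_j]$, and put $W=\lceil2p\,\sigma_{N_{j-1}}\rceil\approx2^j$. By \eqref{eq:scales} there is a prime $q>1000$ with $pq\approx W^3$. Take $G=\Z/p\Z\times\Z/q\Z$.

A Poisson number of uniform elements of $\Z/p\Z$, with mean $W$, hits the residues independently, each with probability $1-e^{-W/p}\ge\sigma_{N_{j-1}}$. So we can couple $S$ with the selectors in such a way that, with probability $1-e^{-cW}$, the first coordinates of $S$ contain $\operatorname{supp}\mu_j$ modulo $p$. Apply the bounds above to $A\times\Z/q\Z$, with $\kappa\approx2^s$. The function $d$ depends only on the first coordinate and dominates $2^j\mu_j*\one_A$, whose support lies in an interval shorter than $p$. This proves the assertion at scale $j$ with probability $1-O(2^{-j/2})$. The Borel--Cantelli lemma completes the proof, the finitely many remaining scales being absorbed in the constant. \qed

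\section{Overview of the Proof of Proposition \ref{prop:bil}}\label{sec:overview}

Think of $t$ as a large constant. Fourier analysis gives \eqref{eq:bil} only with an extra logarithm. The set $A$ has about $W^2$ points, whereas a union bound over the choice of $V$ can handle only objects determined by a small multiple of $W$ points.

Suppose that \eqref{eq:bil} fails. From a sample of $A$ of the permitted size we can find a set $C$, the \emph{container}, of density $\gamma=t^{-101}$ that holds most of the excess. This is the step that needs $N\lesssim W^3$, and it gains only a constant factor.

However, a container makes the next sample more informative. We compress $Z_U^*T_J$ to $C$, where $J$ is a small subset of $V$, and find that the compression has few large singular values. A still smaller sample then yields a container of density $\gamma^{1.01}$. To control the singular values we must keep $J$ away from an exceptional set. That set is polynomially sparse and has a short description, so it contains few elements of $V$.

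The sample sizes decrease geometrically, so we can iterate until the container has $O(W^{2.05})$ elements. At that point a matrix Khintchine inequality handles all subsets of the container at once.

\section{Probabilistic Estimates}\label{sec:prob}

With probability $1-O(1/W)$ the $2W$ elements of $U$ and $V$ are distinct, and we treat $U$ and $V$ as disjoint sets.

\subsection{Representation counts}
Let $S=(u_1,\dots,u_n)$ with $n\le2W$. For $j\le2000$ and $c\in\Z^j$ with $0<|c_l|\le1000$, let $r_c(x)$ count the tuples of distinct indices with $\sum_lc_lu_{i_l}=x$, and let $\bar r_c\le n^j/N$ be its mean over $G$. Call $S$ \emph{regular} if $\|Z_S\|\le L\sqrt W$ and, with suitable fixed constants,
\[
r_c\lesssim1\quad(j\le2),\qquad|r_c-\bar r_c|\lessapprox W^{(j-3)/2}\quad(j\ge3).
\]

\begin{lemma}\label{lem:regular}
A list of at most $2W$ independent uniform elements is regular with probability $1-O(N^{-10})$.
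\end{lemma}

\begin{proof}
The bound on $Z_S$ is Hoeffding's inequality. For $j\le3$ we count disjoint representations, as in \cite{ET}. The probability that some $x$ has $m$ representations with disjoint index sets is at most $N(n^j/N)^m/m!$. This is $O(N^{-10})$ for a constant $m$ if $j\le2$, and for $m=\lceil L^2\rceil$ if $j=3$. By the case $j-1$, each index occurs in $O(1)$ representations of $x$. This proves the claim for $j\le3$, for $S$ and all its initial segments.

For $j\ge4$, reveal the $u_i$ in order. The increment of $r_c(x)-\bar r_c$ at step $i$ is a sum of $j$ centered counts of order $j-1$, formed from the earlier elements and evaluated at the uniform points $x-c_lu_i$. So it has conditional mean zero. Stop the martingale if the bound of order $j-1$ fails. Azuma's inequality gives that bound multiplied by $L\sqrt W$, for all $x$ and all initial segments, outside an event of probability $O(N^{-10})$.
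\end{proof}

\begin{lemma}\label{lem:kernel}
Let $S$ be regular and $H\subseteq G$.
\begin{enumerate}
\item[(a)] For $1\le p\le1000$, the entries of $(Z_S^*Z_S)^p$ are $O(W^p)$ on the diagonal and $O(W^{p-1})$ off it.
\item[(b)] $\|T_SP_H\|^2=\|T_S^*P_H\|^2\le L^2W+4W^2|H|/N$.
\item[(c)] If $|H|\le W^{1.4}$, then $\|T_SP_H\|^2\lesssim W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Expand $(T_S^*T_S)^p$ and group the $2p$ indices by their coincidences. If $j$ of the groups have nonzero net coefficient, then at most $p-j/2$ have net coefficient zero. Such a pattern contributes $O(W^{p-j/2})$ times a function $r_c$ of order $j$, or times $\delta_0$ if $j=0$. The case $j=1$ cannot occur, since the coefficients sum to zero. Now subtract the means and use regularity.

(b) Separate the trivial character from the others.

(c) Let $s=\widehat{\one_S}$ and $r=r_{(1,1,-1,-1)}$. Inclusion--exclusion gives $|s|^4=\hat r+O(W|s|^2+W^2)$, so $|s|^4\le2\hat r+O(W^2)$. For a unit vector $g$ supported on $H$, it follows that
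\[
\|Z_Sg\|_2^4\le\|Z_S^*Z_Sg\|_2^2\le2\|r-\bar r\|_\infty|H|+O(W^2)\lesssim W^2 .
\]
The trivial character contributes at most $4W^2|H|/N\le W$ to $\|T_Sg\|_2^2$.
\end{proof}

We also use the restricted isometry theorem for random Fourier samples, due to Rudelson and Vershynin \cite{RV}; see \cite[Theorem 12.31]{FR}. It implies that, with probability $1-O(N^{-10})$, the matrix $(\xi(v))_{v\in V,\,\xi\in\Gamma}$ has norm at most $\sqrt{2W}$ for every set $\Gamma$ of at most $W/L^5$ characters. Hence
\begin{equation}\label{eq:rip}
\sum_{\xi\in\Gamma}|\widehat{\one_J}(\xi)|^2\le2W^2\qquad\text{for all }J\subseteq V,\ |\Gamma|\le W/L^5 .
\end{equation}

\subsection{An incidence bound}
For $x,a\in G$ and $(u,v)\in U\times V$, let $F_x(a;u,v)$ be the number of $(u',v')\in U\times V$ with
\[
u'\ne u,\qquad v'\ne v,\qquad x+v-u=a+v'-u'.
\]

\begin{lemma}\label{lem:incidence}
With probability $1-O(1/W)$, for all $x\in G$, all $E\subseteq G$ with $|E|\le W$, and all $\mathcal P\subseteq U\times V$,
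\[
\sum_{a\in E}\sum_{(u,v)\in\mathcal P}F_x(a;u,v)\lesssim W|\mathcal P|^{1/2}+W^{1.995}.
\]
\end{lemma}

\begin{proof}
Write $F=F_x$. We may assume that $U\cup V$ is regular, so that
\begin{equation}\label{eq:F}
F\lesssim1,\qquad\sum_uF(a;u,v)\lessapprox1,\qquad\sum_{u,v}F(a;u,v)\lesssim W.
\end{equation}
Let $h=\lceil W^{0.001}\rceil$ and $\psi_B(v)=\sum_{a\ne b\in B}\sum_uF(a;u,v)F(b;u,v)$. We first show that, with the required probability,
\begin{equation}\label{eq:psi}
\sum_{v\in V}\min(h,\psi_B(v))\lesssim|B|^2+hL|B|\qquad\text{for all $x$ and all $B\subseteq G$.}
\end{equation}

Fix a partition of the indices, giving $V=V_1\cup V_2$. For $v\in G$, let $\psi^1_B(v)$ be the same count with both primed elements $v'$ taken from $V_1$. If $U\cup V_1$ is regular, then $\rho=\one_{V_1}*\one_{-U}$ satisfies $\sum_y\rho(y-a)\rho(y-b)\lesssim W$ for $a\ne b$. Hence $\sum_{v\in G}\psi_B^1(v)\lesssim W^2|B|^2$. Given $U$ and $V_1$, the sum $\sum_{v\in V_2}\min(h,\psi^1_B(v))$ therefore has mean $O(|B|^2)$. By Chernoff's bound it exceeds twice its mean plus $h\lambda$ with probability at most $e^{-\lambda}$. Taking $\lambda$ to be a large multiple of $L|B|$, we see that this sum obeys the bound in \eqref{eq:psi} for all $x$ and $B$, with probability $1-O(N^{-10})$.

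By Markov's inequality we may assume that this holds for all but a fraction $N^{-5}$ of the partitions. For each $v$, choose $\min(h,\psi_B(v))$ of the configurations counted by $\psi_B(v)$. Under a random partition, each has $v\in V_2$ and its primed elements in $V_1$ with probability at least $1/8$. Averaging gives \eqref{eq:psi}.

Now put $d(u,v)=\sum_{a\in E}F(a;u,v)$. By \eqref{eq:F}, and \eqref{eq:psi} with $|B|=2$, we have $\sum d^2\lesssim hLW^2$. So the pairs with $d>W^{0.01}$ contribute at most $W^{1.995}$ to $\sum d$. For distinct $a,b\in E$ let
\[
w_v(a,b)=\sum_{u:\ d(u,v)\le W^{0.01}}F(a;u,v)F(b;u,v).
\]
By \eqref{eq:F}, these weights are $\lessapprox1$, their row sums are $\lessapprox W^{0.01}$, and their total is $\lessapprox W^{1.01}$. Let $B$ contain each point of $E$ independently with probability $q=W^{-0.6}$, and put $\zeta_v=\sum_{a\ne b\in B}w_v(a,b)\le\psi_B(v)$. Then
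\[
\E\zeta_v^2\lessapprox(1+qW^{0.01}+q^2W^{1.01})\,\E\zeta_v\lessapprox\E\zeta_v,
\]
so $\E\min(h,\zeta_v)\ge\E\zeta_v-\E\zeta_v^2/h\ge\frac12\E\zeta_v$. Taking expectations in \eqref{eq:psi} yields $\sum_v\sum_{a\ne b}w_v(a,b)\lesssim W^2$. The terms with $a=b$ are covered by \eqref{eq:F}. Hence $\sum_{d\le W^{0.01}}d^2\lesssim W^2$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Objects with short descriptions}
In Sections \ref{sec:sampling} and \ref{sec:proof} we build certain sets, matrices and functions by fixed deterministic rules. The only inputs to these rules are $G$, $W$, $U$, and a finite list of elements of $G$ and integers in $[0,N]$. The length of the list is the \emph{cost} of the object. Any element of $V$ or of $A$ that a rule uses must be entered on the list. Thus, given $U$, the objects of cost at most $m$ form a family of size $N^{O(m)}$ that does not depend on $V$.

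\begin{lemma}\label{lem:cost}
With probability $1-O(N^{-10})$, the following hold.
\begin{enumerate}
\item[(a)] If $m\ge W/L$, and $E\subseteq G$ has cost at most $m$ and size at most $W^{-0.005}N$, then $|V\cap E|\lesssim m$.
\item[(b)] If $\psi:G\to[-L^4,L^4]$ has cost at most $W^{1/2}$, then $\sum_{V}\psi\le\frac WN\sum_{G}\psi+W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $E$ and $k\ge m$ we have $\mathbb P(|V\cap E|\ge k)\le(eW^{0.995}/k)^k\le W^{-0.004k}$. This beats $N^{O(m)}$ when $k$ is a large multiple of $m$. In (b), Hoeffding's inequality gives failure probability at most $\exp(-W/(2L^8))$ for each $\psi$, which beats $N^{O(\sqrt W)}$.
\end{proof}

From now on we fix $U$ and $V$ satisfying \eqref{eq:rip} and the conclusions of Lemmas \ref{lem:incidence} and \ref{lem:cost}. By Lemma \ref{lem:regular} and Markov's inequality, we may also assume that $U$, $V$ and $U\cup V$ are regular, and that for each $n$ at least half of the $n$-element subsets of $V$ are regular. All further randomness is auxiliary.

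We also fix $t$ and a nonempty $A$ as in Proposition \ref{prop:bil}. The left side of \eqref{eq:bil} is at most $tW|A|$, so we may assume that $t$ exceeds any given constant.

\section{A Sampling Lemma}\label{sec:sampling}

The next lemma produces all of our containers. It says that if a quadratic form is large on every sizeable part of a set $D$, then most of $D$ can be located from a small sample.

\begin{lemma}\label{lem:capture}
Let $L^{-74}\le\eta\le1/t$ and $\eta^2\le\theta\le1$. Let $Q$ be a real positive semidefinite matrix on $G$ with $\|Q\|\lessapprox1$, put $\varrho=N^{-1/2}\|Q\|_F$, and suppose that
\begin{equation}\label{eq:spread}
\sum_{a:\ |Q(x,a)|>\eta^{20}/W}|Q(x,a)|\le\eta^{20}\qquad\text{for all }x\in G.
\end{equation}
Let $D\subseteq A$ be such that $\langle Qf,f\rangle\ge\eta^{10}|A|$ whenever $0\le f\le\one_D$ and $\sum f=\theta|A|$. Then there is a set $C'$, obtained from $Q$ at additional cost $O(\eta W)$, with
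\[
|D\setminus C'|\lesssim\theta|A|,\qquad|C'|\le\eta^{-30}\varrho N+W^{2.01}.
\]
\end{lemma}

\begin{proof}
At most $\varrho N$ points $a$ have $\|Q\delta_a\|_2^2>\varrho$. Put them in $C'$ and remove them from $D$. We may assume that still $|D|\ge\theta|A|$.

Let $f$ minimize $\langle Qf,f\rangle$ subject to $0\le f\le\one_D$ and $\sum f=\theta|A|$. If $x\in D$, $f(x)<1$ and $f(x')>0$, then mass can be moved from $x'$ to $x$, so $Qf(x)\ge Qf(x')$. Averaging over $x'$ with weight $f$ gives $Qf(x)\ge h:=\eta^{10}$. This holds for all but at most $\theta|A|$ points $x\in D$.

Let $q=\eta^2/W$, let $B$ contain each $a$ independently with probability $qf(a)$, and put $\zeta=q^{-1}Q\one_B$. Since $|A|\le N/(\eta W)$,
\begin{equation}\label{eq:zeta}
\E\|\zeta\|_2^2\le\|Qf\|_2^2+q^{-1}\varrho|A|\le L^{O(1)}W^2+\eta^{-3}\varrho N.
\end{equation}
Fix $x$ with $Qf(x)\ge h$. Write $\zeta(x)=\zeta_1+\zeta_2$, where $\zeta_2$ comes from the entries that appear in \eqref{eq:spread}. Then $\E|\zeta_2|\le\eta^{20}$. The variable $\zeta_1$ has mean at least $h/2$ and is a sum of independent terms bounded by $h$, so $\E\zeta_1^4\lesssim(\E\zeta_1^2)^2$. The Paley--Zygmund inequality gives $\mathbb P(|\zeta_1|\ge h/4)\gtrsim1$. As $\eta$ is small, it follows that $\mathbb P(|\zeta(x)|\ge h/8)\gtrsim1$.

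Take $\lceil1/\theta\rceil$ independent samples $B$, and add all the sets $\{|\zeta|\ge h/8\}$ to $C'$. The expected number of points of $D$ that are missed is $O(\theta|A|)$. The expected total size of the samples is at most $2q|A|\lesssim\eta W$. The expected number of points added is $O(\eta^{-22})$ times the right side of \eqref{eq:zeta}. By Markov's inequality, some outcome is within a factor $4$ of all three bounds.
\end{proof}

\section{Proof of Proposition \ref{prop:bil}}\label{sec:proof}

\subsection{Light collisions}
A \emph{collision} is a tuple $(a',a,u,v)\in A\times A\times U\times V$ with $a'+u=a+v$. Its \emph{upper center} is $a+v$, and its \emph{lower center} is $a-u=a'-v$. By Lemma \ref{lem:kernel}(c) and Cauchy--Schwarz,
\begin{equation}\label{eq:heavy}
\#\{\text{collisions with a center in }H\}\lesssim W|A|\qquad\text{if }|H|\le W^{1.4}.
\end{equation}

Call a collision \emph{light} if its upper center $y$ satisfies $n(y),n'(y)\le t$ and its lower center $z$ satisfies $T^*_{U\cup V}\one_A(z)\le W^{0.9}$. By Lemma \ref{lem:kernel}(b), the last condition fails for $\lessapprox W^{1.2}$ points $z$. So the left side of \eqref{eq:bil} exceeds the number of light collisions by $O(W|A|)$.

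Let $\Lambda_v(a',a)$ be the number of $u$ for which $(a',a,u,v)$ is a light collision. For $A_1,A_2\subseteq A$ define the \emph{excess}
\[
\mathcal E(A_1,A_2):=\sum_{v\in V}\Big(\langle\Lambda_v\one_{A_2},\one_{A_1}\rangle-\frac{W|A_1||A_2|}N\Big).
\]
It is additive in each argument, and it remains to prove that
\begin{equation}\label{eq:goal}
\mathcal E(A,A)\le O(t^{4/5}W|A|).
\end{equation}
Three facts follow directly from the definition of lightness.
\begin{enumerate}
\item[(L1)] Each $v$ occurs in at most $t|A|$ light collisions.
\item[(L2)] Each point occurs as $a$ in at most $tW$ light collisions, and likewise as $a'$.
\item[(L3)] If one of $a,a'$ and one of the two centers are prescribed, there are at most $W^{0.9}$ light collisions.
\end{enumerate}
These facts are preserved when we exchange $a$ with $a'$ and replace $(U,V)$ by $(-U,-V)$. So are regularity, \eqref{eq:rip} and Lemma \ref{lem:incidence}. The next two lemmas use nothing else, and so they also hold with the roles of $A_1$ and $A_2$ exchanged.

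Given $A_1$, define functions on $A$ by $z_v=\Lambda_v^*\one_{A_1}-W|A_1|/N$. Then, using (L1) and (L3) for the second bound,
\begin{equation}\label{eq:z}
\mathcal E(A_1,R)=\sum_{v\in V}\langle z_v,\one_R\rangle,\qquad\sum_{v\in V}\|z_v\|_2^2\lessapprox W^{1.9}|A|.
\end{equation}

\subsection{The first container}

\begin{lemma}\label{lem:first}
For any $A_1,A_2\subseteq A$ there is a set $C'$ of cost $O(t^{-1/5}W)$ with
\[
|C'|\le\tfrac12t^{-101}N,\qquad\mathcal E(A_1,A_2\setminus C')\le O(t^{4/5}W|A|).
\]
\end{lemma}

\begin{proof}
Choose a random subset of $V$ of size $m=\lceil t^{-1/5}W\rceil$. By \eqref{eq:z} and Chebyshev's inequality, some regular choice $J$ satisfies
\begin{equation}\label{eq:first}
\Big\|\frac Wm\sum_{v\in J}z_v-\sum_{v\in V}z_v\Big\|_2\le W^{0.96}|A|^{1/2}.
\end{equation}
Put $K=W^{-1}Z_U^*T_J$ and $D=\{a\in A_2:K^*\one_{A_1}(a)\ge t^{3/5}\}$. Define
\[
Q=t^{-200}\big((Z_U^*Z_U/W)^{500}+(Z_J^*Z_J/W)^{500}\big).
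\]
At a frequency where the multiplier of $K^*K$ equals $\lambda\ge t/2$, that of $Q$ is at least $t^{-200}\lambda^{250}\ge\lambda$. Hence $\langle Qf,f\rangle\ge\|Kf\|_2^2-\frac t2\|f\|_2^2$ for all $f$.

Let $\theta=t^{-1/5}$, and let $0\le f\le\one_D$ have sum $\theta|A|$. Pairing $Kf$ with $\one_{A_1}$ gives $\|Kf\|_2^2\ge t^{6/5}\theta^2|A|=t\theta|A|$, while $\|f\|_2^2\le\theta|A|$. So $\langle Qf,f\rangle\ge|A|$. Lemma \ref{lem:kernel}(a) gives \eqref{eq:spread} with $\eta=1/t$, and also $\varrho\lesssim t^{-200}$. Lemma \ref{lem:capture} therefore provides a set $C'$ of the required size and cost.

By (L2), the excess from $D\setminus C'$ is at most $O(\theta tW|A|)$. On $A_2\setminus D$ we have $\sum_{v\in J}z_v\le WK^*\one_{A_1}\le t^{3/5}W$. By \eqref{eq:first}, the excess from any subset of $A_2\setminus D$ is at most $2t^{4/5}W|A|$.
\end{proof}

\subsection{Shrinking the container}

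\begin{lemma}\label{lem:shrink}
Let $L^{-74}\le\eta\le1/t$ and $W^{-0.95}\le\gamma\le\eta^{101}$. Suppose that $|C|\le\gamma N$ and $A_1,A_2\subseteq A\cap C$. Then there are sets $C',E\subseteq G$, obtained from $C$ at additional cost $O(\eta W)$, with $|C'|\le\frac12\gamma^{1.01}N$, $|E|\le W^{-0.01}N$ and
\[
\mathcal E(A_1,A_2\setminus C')\le O(\eta W|A|)+\sum_{v\in V\cap E}\langle\Lambda_v\one_{A_2\setminus C'},\one_{A_1}\rangle .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: choosing a subset of $V$.}
Put $K_v=W^{-1}P_CZ_U^*\tau_vP_C$ and $K_J=\sum_{v\in J}K_v$. For every $J\subseteq V$, Lemma \ref{lem:kernel}(b) gives
\begin{equation}\label{eq:KJ}
\|K_J\|\le W^{-1}\|Z_U\|\,\|T_VP_C\|\lessapprox\sqrt{\gamma W}.
\end{equation}
Start with $J=\varnothing$ and perform $m=\lceil\eta W\rceil$ steps. At step $l$, put
\[
\Theta=\|K_J\|_{S_4}^4,\qquad\phi(v)=\tr(K_v^*K_JK_J^*K_J).
\]
The matrices $N^{-1/2}\tau_v$ are orthonormal for the Frobenius inner product, so Bessel's inequality and \eqref{eq:KJ} give
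\[
\frac1N\sum_{v\in G}\phi(v)^2\le W^{-2}\|Z_UK_JK_J^*K_J\|_F^2\lessapprox\gamma\Theta .
\]
Hence $E_l:=J\cup\{v:|\phi(v)|>W^{0.011}\sqrt{\gamma\Theta}\}$ has at most $W^{-0.02}N$ elements. Draw $v$ uniformly from $V$, and add it to $J$ unless $v\in E_l$.

If $v$ is added, expanding the fourth power shows that $\Theta$ increases by at most
\[
4\phi(v)+O\big(\|K_J^*K_v\|_F^2+\|K_JK_v^*\|_F^2+\|K_v\|_{S_4}^4\big).
\]
The last term is at most $L^4\gamma N/W^2$. The mean of $\|K_J^*K_v\|_F^2$ over $v\in V$ is at most $W^{-1}\sqrt\Theta\,\|\sum_VK_vK_v^*\|_F$, and
\[
\sum_{v\in V}K_vK_v^*=W^{-2}P_CZ_U^*\diag\Big(\frac{W|C|}N+Z_V\one_C\Big)Z_UP_C .
\]
By Lemma \ref{lem:kernel}(a), $\|P_CZ_U^*Z_U\|_F^2\lesssim W^2|C|$. Also $\|Z_V\one_C\|_2^2\le L^2W|C|$. So the displayed matrix has Frobenius norm $\lesssim\gamma^{3/2}\sqrt N+L^3W\sqrt\gamma$. The same holds for $\sum_VK_v^*K_v$, because convolutions commute.

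Put $b=\gamma^{3/2}\sqrt N+W^{1.011}\sqrt\gamma$. The conditional mean of each increment of $\Theta$ is then at most $O((b\sqrt\Theta+b^2)/W)=O((\Theta+b^2)/W)$. There are at most $W$ steps, so the final value satisfies $\E\Theta\lesssim b^2$.

Let $\pi(v)$ be the proportion of steps $l$ with $v\notin E_l$. The difference $\sum_{J}z_v-\frac mW\sum_{V}\pi(v)z_v$ is a sum of martingale differences, and its mean square norm is at most $\sum_V\|z_v\|_2^2$. By \eqref{eq:z}, we can fix an outcome with
\begin{equation}\label{eq:outcome}
\|K_J\|_{S_4}^4\lesssim b^2,\qquad\Big\|\sum_{v\in J}z_v-\frac mW\sum_{v\in V}\pi(v)z_v\Big\|_2\le W^{0.96}|A|^{1/2}.
\end{equation}
Put $E=\{v\in G:1-\pi(v)>W^{-0.01}\}$, so that $|E|\le W^{-0.01}N$. The $m$ draws determine both $J$ and $E$.

\smallskip
\emph{Step 2: two modifications of $K_J$.}
Let $\beta=\eta^{100}\ge2\gamma$, and put
\[
H_+=\{T_U\one_C>\beta W\},\qquad H_-=\{T_J^*\one_C>\beta W\}.
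\]
Chebyshev's inequality for $Z_U\one_C$ and $Z_V^*\one_C$ gives $|H_\pm|\lessapprox\gamma W^2$. For $x,y\in C$, let $k(y,x)$ count the pairs $(u,v)\in U\times J$ with
\[
y+u=x+v,\qquad x+v\notin H_+,\qquad x-u\notin H_-,
\]
and let $k=0$ outside $C\times C$. The matrix $W^{-1}(P_CT_U^*T_JP_C-k)$ is nonnegative and entrywise at most
\[
W^{-1}\big(T_U^*P_{H_+}T_V+T_VP_{H_-}T_U^*\big).
\]
This majorant has rank $\lessapprox\gamma W^2$ and, by Lemma \ref{lem:kernel}(b), norm $\lessapprox1$. So the fourth power of its $S_4$ norm is $\lessapprox\gamma W^2$.

Next let $\lambda=L^3\eta^{-3}$ and $\Gamma=\{\xi:|\widehat{\one_J}(\xi)|>\lambda\sqrt W\}$, and let $\Delta$ be the part of the convolution operator $W^{-1}Z_U^*T_J$ with frequencies in $\Gamma$. By \eqref{eq:rip}, we must have $|\Gamma|\le W/L^5$, and then $\sum_\Gamma|\widehat{\one_J}|^2\le2W^2$. It follows that
\[
|\Delta(y,x)|\le\frac{2LW}{\lambda N}\le\frac{\eta^3W}N,\qquad\|\Delta\|_F^2\lessapprox W,\qquad\|K_J-P_C\Delta P_C\|\le L\lambda .
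\]
With \eqref{eq:KJ} this gives $\|P_C\Delta P_C\|_{S_4}^4\le\|P_C\Delta P_C\|^2\|\Delta\|_F^2\lessapprox\gamma W^2$.

Define
\[
K=W^{-1}k-P_C(|J|\Pi+\Delta)P_C,\qquad Q=K^*K .
\]
The matrix $K$ differs from $K_J$ by the two matrices just estimated. Hence $\|Q\|\lessapprox1$, and \eqref{eq:outcome} gives
\begin{equation}\label{eq:rho}
\varrho=N^{-1/2}\|K\|_{S_4}^2\lesssim\gamma^{3/2}+\gamma^{1/2}W^{-0.489}\le\gamma^{3/2}+\gamma W^{-0.014}.
\end{equation}

\smallskip
\emph{Step 3: verification of \eqref{eq:spread}.}
Fix $x$. We have $|K(y,x)|\le W^{-1}k(y,x)+2(W/N)\one_C(y)$ and $k\lesssim1$. By the definition of $H_+$, the set $\mathcal P$ of pairs $(u,v)$ counted by $\sum_yk(y,x)$ has at most $\beta W^2$ elements, and the same bound holds in every column. Therefore
\[
Q(x,x)\lesssim\beta,\qquad|Q(x,a)|\le W^{-2}\sum_yk(y,x)k(y,a)+O(\beta/W).
\]
Let $a\ne x$. The sum counts certain solutions of $x+v-u=a+v'-u'\in C$. If $u=u'$, there are $O(1)$ choices of $(v,v')$, and then at most $\beta W$ choices of $u$, because $x+v\notin H_+$. If $v=v'$, there are $O(1)$ choices of $(u,u')$, and then at most $\beta W$ choices of $v$, because $x-u\notin H_-$. Thus
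\[
|Q(x,a)|\le W^{-2}\sum_{(u,v)\in\mathcal P}F_x(a;u,v)+O(\beta/W).
\]
By Lemma \ref{lem:incidence}, any collection of at most $W$ entries of the row has absolute sum $O(\sqrt\beta)=O(\eta^{50})$. So fewer than $W$ entries exceed $\eta^{20}/W$, and \eqref{eq:spread} follows.

\smallskip
\emph{Step 4: the new container.}
Let $D=\{a\in A_2:K^*\one_{A_1}(a)\ge\eta^2\}$ and $\theta=\eta^2$. If $0\le f\le\one_D$ has sum $\theta|A|$, pairing $Kf$ with $\one_{A_1}$ gives $\langle Qf,f\rangle\ge\eta^8|A|$. So Lemma \ref{lem:capture} applies. Let $C'$ be the union of the set it provides and
\[
C_1=\{T_J^*\one_{H_+}+T_U\one_{H_-}>W^{0.05}\}.
\]
Markov's inequality gives $|C_1|\lessapprox\gamma NW^{-0.05}$. By \eqref{eq:rho} and the bounds on $\gamma$,
\[
|C'|/N\lesssim\gamma^{1.2}+L^{O(1)}\gamma W^{-0.014}.
\]
Since $t$ is large and $\gamma^{0.01}\ge W^{-0.0095}$, we get $|C'|\le\frac12\gamma^{1.01}N$.

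By (L2), the excess from $D\setminus C'$ is at most $O(\eta^2tW|A|)=O(\eta W|A|)$. Let $R=A_2\setminus(D\cup C')$ and $a\in R$. As $a\notin C_1$, (L3) shows that at most $W^{0.95}$ light collisions $(a',a,u,v)$ with $v\in J$ have their upper center in $H_+$ or their lower center in $H_-$. Also $|\Delta^*\one_{A_1}|\le\eta^3t\le\eta^2$. Hence
\[
\sum_{v\in J}z_v(a)\le WK^*\one_{A_1}(a)+\eta^2W+W^{0.95}\le3\eta^2W .
\]
By \eqref{eq:outcome}, $\sum_V\pi(v)\langle z_v,\one_R\rangle\le4\eta W|A|$. Finally, by (L1),
\[
\sum_{v\in V}(1-\pi(v))\langle z_v,\one_R\rangle\le W^{-0.01}tW|A|+\sum_{v\in V\cap E}\langle\Lambda_v\one_R,\one_{A_1}\rangle .
\]
Adding these bounds proves the lemma.
\end{proof}

\subsection{Small containers}

\begin{lemma}\label{lem:small}
Suppose that $C$ has cost $O(t^{-1/5}W)$ and $|C|\le W^{-0.95}N$. Then $\mathcal E(A_1,A_2)\le O(t^{4/5}W|A|)$ for all $A_1,A_2\subseteq A\cap C$.
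\end{lemma}

\begin{proof}
We first replace $A_1,A_2$ by sets of small cost. By Hoeffding's inequality, some sample of $\lceil W^{0.3}\rceil$ elements of $V$ determines $T_V\one_C$ and $T_V^*\one_C$ everywhere to within $W^{0.9}/4$. From it we obtain sets $H_\pm$ with
\[
\{T_V\one_C>W^{0.9}\}\subseteq H_+\subseteq\{T_V\one_C>W^{0.9}/2\},
\]
and likewise for $H_-$ with $T_V^*$. Lemma \ref{lem:kernel}(b) gives $|H_\pm|\lesssim W^{1.3}$. Define matrices on $C\times C$ by
\[
M_v(y,x)=\one_U(x+v-y)\,\one_{\{x+v\notin H_+\}}\one_{\{y-v\notin H_-\}} .
\]
Entrywise, $M_vM_v^*\le P_CT_U^*P_{(C+v)\setminus H_+}T_UP_C$. Hence
\[
\Big\|\sum_{v\in V}M_vM_v^*\Big\|\le W^{0.9}\|T_UP_C\|^2\lesssim W^{1.95}.
\]
The same bound holds for $\sum_VM_v^*M_v$, using $H_-$. For independent random signs $\varepsilon_v$, the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tr} bounds $\E\|\sum\varepsilon_vM_v\|$ by $\sqrt{2\log(2N)}$ times the square root of the larger of these two norms. So $\E\|\sum\varepsilon_vM_v\|\lessapprox W^{0.975}$.

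For pairs $B=(B_1,B_2)$ of subsets of $C$, each of size at most $|A|$, put
\[
g_v(B)=\min\Big\{t,\ \frac1{|A|}\Big(\langle M_v\one_{B_2},\one_{B_1}\rangle-\frac{W|B_1||B_2|}N\Big)\Big\}.
\]
By (L1) and \eqref{eq:heavy}, $\mathcal E(A_1,A_2)\le|A|\sum_Vg_v(A_1,A_2)+O(W|A|)$.

Let $J$ contain each element of $V$ independently with probability $q=W^{-0.01}$. By symmetrization and the contraction principle \cite[Theorem 4.12]{LT}, which removes the $1$-Lipschitz map $\min(t,\cdot)$ at the price of a factor $2$,
\[
\E\max_B\Big|\sum_{v\in J}g_v(B)-q\sum_{v\in V}g_v(B)\Big|\lesssim\E\Big\|\sum_{v\in V}\varepsilon_vM_v\Big\|+t\sqrt W\lessapprox W^{0.975}.
\]
Fix $J$ with $|J|\lesssim qW$ for which this maximum is at most $qW$. Let $B$ be the first maximizer of $\sum_Jg_v$ in a fixed ordering. Then $B$ has cost $O(t^{-1/5}W)$, and
\[
\sum_{v\in V}g_v(A_1,A_2)\le\sum_{v\in V}g_v(B)+2W\le\sum_{v\in V}\min(t,c(v))+2W,
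\]
where $c(v)=|A|^{-1}\langle Z_U^*\tau_v\one_{B_2},\one_{B_1}\rangle$. Note that $c\ge-t$ and $\sum_Gc=0$.

We now approximate $c$ by a function of much smaller cost. With $\phi_i=\widehat{\one_{B_i}}/|A|$,
\[
c(v)=\frac{|A|}N\sum_{\xi\ne1}\widehat{\one_U}(\xi)\phi_1(\xi)\overline{\phi_2(\xi)}\,\xi(v).
\]
Some sample of $\lceil W^{0.3}\rceil$ points of $B_i$ determines $\phi_i$ uniformly to within $W^{-0.1}$. Set this approximation to zero where its modulus is at most $2W^{-0.1}$. The result $\phi_i'$ satisfies $|\phi_i'|\le2|\phi_i|$ and $|\phi_i-\phi_i'|\le3W^{-0.1}$. Let $c'$ be the real part of the sum above with $\phi_i'$ in place of $\phi_i$. It has cost at most $W^{1/2}$. Since $\sum_\xi|\phi_i|^2\le N/|A|$,
\[
\frac1N\sum_{v\in G}|c-c'|^2\lesssim\frac{|A|^2}{N^2}\,L^2W\cdot W^{-0.2}\frac N{|A|}\lessapprox W^{-0.2}.
\]
By Lemma \ref{lem:cost}(a), the set $\{|c-c'|>1\}$ contains $O(t^{-1/5}W)$ elements of $V$. Let $\psi$ be $c'$ truncated to $[-t,t]$. Then $|\min(t,c)-\psi|\le\min(2t,|c-c'|)$, so $\psi$ has mean at most $1$ on $G$. Lemma \ref{lem:cost}(b) gives $\sum_V\psi\le2W$. Therefore $\sum_V\min(t,c)\le3W+O(t^{4/5}W)$.
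\end{proof}

\subsection{Conclusion}
Start with $A_1=A_2=A$. Apply Lemma \ref{lem:first} and replace $A_2$ by $A_2\cap C'$. Then do the same for $A_1$. The union of the two containers has density at most $\gamma_0=t^{-101}$, and the excess has decreased by at most $O(t^{4/5}W|A|)$.

Put $\eta_i=2^{-i}/t$ and $\gamma_{i+1}=\gamma_i^{1.01}$. Since $t$ is large, $\gamma_i\le\eta_i^{101}$ for all $i$. As long as $\gamma_i\ge W^{-0.95}$ we have $1.01^i\le L$, and so $\eta_i\ge L^{-74}$. For each such $i$, apply Lemma \ref{lem:shrink} to $A_2$ and then to $A_1$, each time intersecting with the set $C'$ obtained. The union of these two sets is the next container, and it has density at most $\gamma_{i+1}$.

The total cost is $O(t^{-1/5}W+\sum_i\eta_iW)=O(t^{-1/5}W)$. The union $E^*$ of the $O(\log L)$ exceptional sets has density at most $W^{-0.005}$, so $|V\cap E^*|\lesssim t^{-1/5}W$ by Lemma \ref{lem:cost}(a). The subsets of $A\times A$ discarded at different stages are disjoint. By (L1), the iteration therefore decreases the excess by at most
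\[
O\Big(\sum_i\eta_iW|A|\Big)+t|A|\,|V\cap E^*|\lesssim t^{4/5}W|A| .
\]
Lemma \ref{lem:small} bounds the excess that remains. This proves \eqref{eq:goal}, and hence Proposition \ref{prop:bil} and Theorem \ref{thm:main}. \qed

\section{Divergence Along Sparser Sequences}\label{sec:div}

A random sequence of superpolynomial growth has no short additive relations. This lets us use sumsets of the sequence as test sets. Put
\[
k(m):=\min\Big\{m,\ \Big\lfloor\log_2\frac{\ell_{m-1}}{100m}\Big\rfloor\Big\}.
\]

\begin{lemma}\label{lem:sumset}
Almost surely, for all large $m$ with $k=k(m)\ge1$, there are finite nonempty sets $A,B\subset\Z$ with $|B|\ge k2^{m-2}|A|$ and
\[
\sup_N\frac1N\sum_{n\le N}\one_A(x+a_n)\ge2^{-m}\qquad\text{for all }x\in B.
\]
\end{lemma}

\begin{proof}
We first show that the subsets of $\{a_n:2^m<n\le2^{m+k}\}$ of size at most $2^{k+1}$ have distinct sums. The number of pairs of index sets is at most $2^{(m+k)2^{k+2}}\le N_{m-1}^{0.1}$. An equality of two sums determines the last term that does not cancel from the earlier terms. On the event $a_{2^m}\ge N_{m-1}$, that term takes any given value with conditional probability at most
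\[
\sigma_{N_{m-1}}\le2^m/N_{m-1}\le N_{m-1}^{-0.9}.
\]
This event holds for all large $m$ by the strong law, so the claim follows from the Borel--Cantelli lemma.

For $1\le i\le k$ let $S_i=\{a_n:2^{m+i-1}<n\le2^{m+i}\}$. Let $A$ consist of the numbers $-\sum_{u\in F}u$, where $F\subseteq\bigcup_iS_i$ has exactly $2^i-1$ elements in each $S_i$. Define $B_i$ in the same way, but with one more element in $S_i$. The sets $B_i$ are disjoint, and
\[
\frac{|B_i|}{|A|}=\frac{2^{m+i-1}-2^i+1}{2^i}\ge2^{m-2}.
\]
If $x\in B_i$, then $x+u\in A$ for $2^i$ elements $u\in S_i$, so the average with $N=2^{m+i}$ is at least $2^{-m}$. Take $B=\bigcup_iB_i$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:bad} and \ref{thm:orlicz}(b)]
For Theorem \ref{thm:bad}, take $\Psi(x)=x$ and note that $k(m)$ is unbounded above. In Theorem \ref{thm:orlicz}(b) we have $k(m)\gtrsim\log\ell_m$ for large $m$, while $\Phi(i2^m)\lesssim_i2^m\log\ell_m$. In either case, for each $i\ge1$ we can choose a large $m\ge i$ with $k=k(m)\ge1$ and
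\[
\frac{8i\,\Psi(i2^m)}{k2^m}\le2^{-i}.
\]

Let $A,B$ be as in Lemma \ref{lem:sumset}. Rokhlin's lemma gives a set $R$ of positive measure whose images $T^xR$, $x\in A\cup B$, are disjoint. Put $A^*=\bigcup_{x\in A}T^xR$ and $B^*=\bigcup_{x\in B}T^xR$. By ergodicity, for any set there is a translate of $B^*$ that covers at least a proportion $\mu(B^*)/2$ of it. So some $\lceil i/\mu(B^*)\rceil$ translates of $B^*$ cover all of $X$ except a set of measure at most $e^{-i/2}$. The union $Y_i$ of the corresponding translates of $A^*$ has measure at most $8i/(k2^m)$.

Let $f_i=i2^m\one_{Y_i}$. Then $\int\Psi(f_i)\,d\mu\le2^{-i}$, and the supremum of the averages of $f_i$ is at least $i$ outside a set of measure $e^{-i/2}$. Since $\sum_i\mu(Y_i)<\infty$, the function $f=\sup_if_i$ is finite almost everywhere. It satisfies $\int\Psi(f)\,d\mu\le1$, and its averages are unbounded almost everywhere.\end{proof}

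\begin{thebibliography}{99}

\bibitem{AP} N. Alon and H. T. Pham, \emph{Random Cayley graphs and random sumsets}, arXiv:2509.02561.

\bibitem{B1} J. Bourgain, \emph{On the maximal ergodic theorem for certain subsets of the integers}, Israel J. Math. 61 (1988), 39--72.

\bibitem{B2} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989), 5--45.

\bibitem{BM} Z. Buczolich and R. D. Mauldin, \emph{Divergent square averages}, Ann. of Math. 171 (2010), 1479--1530.

\bibitem{BCK} W. Burstein, L. Catani and B. Krause, \emph{Pointwise convergence of random ergodic averages at the $L^1$ endpoint}, arXiv:2610.04106.

\bibitem{Ca} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. USA 59 (1968), 349--353.

\bibitem{Ch} M. Christ, \emph{A weak type $(1,1)$ inequality for maximal averages over certain sparse sequences}, arXiv:1108.5664.

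\bibitem{ET} P. Erd\H os and P. Tetali, \emph{Representations of integers as the sum of $k$ terms}, Random Structures Algorithms 1 (1990), 245--261.

\bibitem{FR} S. Foucart and H. Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}, Birkh\"auser, 2013.

\bibitem{KW} D. J. Kleitman and K. J. Winston, \emph{On the number of graphs without $4$-cycles}, Discrete Math. 41 (1982), 167--172.

\bibitem{KS} B. Krause and Y.-C. Sun, \emph{Quantitative convergence for sparse ergodic averages in $L^1$}, arXiv:2504.12510.

\bibitem{LV1} P. LaVictoire, \emph{An $L^1$ ergodic theorem for sparse random subsequences}, arXiv:0812.3175.

\bibitem{LV2} P. LaVictoire, \emph{Universally $L^1$-bad arithmetic sequences}, arXiv:0905.3865.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{RV} M. Rudelson and R. Vershynin, \emph{On sparse reconstruction from Fourier and Gaussian measurements}, Comm. Pure Appl. Math. 61 (2008), 1025--1045.

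\bibitem{STW} A. Seeger, T. Tao and J. Wright, \emph{Pointwise convergence of lacunary spherical means}, Contemp. Math. 320 (2003), 341--351.

\bibitem{Tr} J. A. Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. 8 (2015), 1--230.

\bibitem{UZ} R. Urban and J. Zienkiewicz, \emph{Weak type $(1,1)$ estimates for a class of discrete rough maximal functions}, Math. Res. Lett. 14 (2007), 227--237.

\end{thebibliography}

\end{document}
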